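\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\haus}{\mathcal{H}}
\newcommand{\spt}{\mathrm{spt}\,}
\newcommand{\reg}{\mathrm{reg}\,}
\newcommand{\sing}{\mathrm{sing}\,}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\mdiv}{\mathrm{div}\,}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\del}{\partial}

\title[A Liouville-type theorem without density bounds]{A Liouville-type theorem for stable hypersurfaces without density bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Sigma\subset\R^{n+1}$ be an area-minimizing boundary, for instance a minimizing hypercone with an arbitrary singular set, and let $M$ be a connected, properly embedded, stable minimal hypersurface disjoint from $\Sigma$. We show that $M$ has Euclidean volume growth, with the same density at infinity as $\Sigma$. In particular, if $\Sigma=\bC_0\times\R^l$ for a smooth, strictly minimizing and strictly stable cone $\bC_0$, then $M$ is the product of a Hardt-Simon leaf with $\R^l$. For stable hypersurfaces this removes the density hypothesis from Liouville theorems of Simon and of Edelen-Sz\'ekelyhidi.
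\end{abstract}
\maketitle

\section{Introduction}

A minimal hypersurface which stays on one side of another is expected to be very rigid, and statements of this kind govern how singularities of minimal hypersurfaces can be perturbed. The Liouville theorems of Simon~\cite{SimonLiouville} and Edelen-Sz\'ekelyhidi~\cite{ES} for cylindrical cones, like the regularity theory on which they rest, assume a bound on the area. In this paper we show that a stable hypersurface satisfies such a bound automatically, with the sharp constant, and that this is so on either side of every minimizing cone.

Throughout, $n\geq3$. We say $M$ is \emph{stable in} an open set $U\subset\R^{n+1}$ if it is a smooth, two-sided, stable minimal hypersurface without boundary, properly immersed in $U$. We write $\theta_M(\infty)\in[1,\infty]$ for the density at infinity. Further notation is explained in Section~\ref{sec:prelim}.

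Our main theorem is as follows.

\begin{theorem}\label{thm:main}
Let $\Sigma$ be a minimizing boundary in $\R^{n+1}$, and let $M$ be connected, stable in $\R^{n+1}$, and disjoint from $\Sigma$. Suppose that either $M$ is embedded, or some tangent cone of $\Sigma$ at infinity has simply connected regular part. Then
\[
\theta_M(\infty)=\theta_\Sigma(\infty),
\]
and $M$ has the same tangent cones at infinity as $\Sigma$, with multiplicity one.
\end{theorem}

Nothing is assumed about the area growth of $M$ or about the singular set of $\Sigma$. For cylindrical cones we obtain a classification. Let $\{H(\lambda)\}_\lambda$ denote the Hardt-Simon foliation~\cite{HS85} of a smooth minimizing hypercone $\bC_0$.

\begin{cor}\label{cor:liouville}
Let $\bC=\bC_0\times\R^l\subset\R^{n+1}$, where $l\geq0$ and $\bC_0$ is a smooth, strictly minimizing and strictly stable hypercone. Let $M$ be connected, stable in $\R^{n+1}$, and disjoint from $\bC$. If $M$ is embedded, or if the link of $\bC_0$ is simply connected, then $M=H(\lambda)\times\R^l$ for some $\lambda\neq0$.
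\end{cor}

For example, the cylinders over the Hardt-Simon leaves are the only connected, two-sided, properly immersed stable minimal hypersurfaces which miss the cylinder over the Simons cone.

Simon~\cite{SimonLiouville} proved that a strictly stable $M$ on one side of such a cone is a cylinder, provided $\theta_M(\infty)<\infty$. He did not need $\bC_0$ to be strictly minimizing. Edelen-Sz\'ekelyhidi~\cite{ES} reached the conclusion of Corollary~\ref{cor:liouville} without stability, provided $\theta_M(\infty)<2\theta_\bC(0)$. Theorem~\ref{thm:main} verifies both density hypotheses, and we deduce the corollary from \cite{ES}. Under an a priori area bound, a multiplicity one theorem for stable hypersurfaces was proved by Wang~\cite[Section 3]{Wang}. The new point here is the area bound itself. When $n\leq6$ it follows from the stable Bernstein theorem (see \cite{HLW} and its references). When $n\geq7$, the Schoen-Simon theory~\cite{SS81} and its extension to immersions by Bellettini~\cite{Bel} both start from a bound on area.

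The proof is local, and gives the following two estimates, whose constants depend only on the dimension.

\begin{theorem}\label{thm:area}
There are $\delta(n),\Lambda(n)>0$ with the following property. Let $\Sigma\ni0$ be a minimizing boundary in $B_1$, and let $M$ be embedded, stable in $B_1$, and disjoint from $\Sigma$. Then every component of $M\cap B_\delta$ has area at most $\Lambda\delta^n$.
\end{theorem}

\begin{theorem}\label{thm:curv}
There is $\eps(n)>0$ with the following property. If $M$ is stable in $B_1$ and lies in $\{x_{n+1}>0\}$, then every point of $M\cap B_\eps$ lies on a graph $\{x_{n+1}=u\}\subset M$, where $u:B^n_{1/20}\to\R$ satisfies $|Du|\leq1/2$.
\end{theorem}

These are analogues of the one-sided curvature estimate of Colding-Minicozzi~\cite{CM04} for embedded disks in $\R^3$. In all dimensions, Colding-Minicozzi~\cite{CM26} recently obtained area bounds, and a stable Bernstein theorem, for hypersurfaces whose height over a hyperplane is small on \emph{both} sides. With a bound on one side only, there can be arbitrarily many sheets just above any given one, and the total area cannot be controlled.

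\begin{remark}
Stability cannot be dropped from Theorem~\ref{thm:main}, since the $n$-dimensional catenoid has density $2$ and misses a hyperplane. For immersions some extra condition is also needed. When $n\geq8$ the cone over the Clifford product $S^1\times S^{n-2}$ is minimizing, and has a leaf diffeomorphic to $S^1\times\R^{n-1}$. The $k$-fold cover of this leaf is stable, and has $k$ times the density of the cone.

We do not prove uniqueness of the foliation constructed in \cite{Wang} for a general minimizing cone. For such cones Theorem~\ref{thm:main} only reduces the classification of one-sided stable hypersurfaces to the multiplicity one case.
\end{remark}

The argument rests on the fact that, on a stable hypersurface, the Laplacian controls the Hessian in $L^2$ (Lemma~\ref{lem:hessian}). This is the Bochner argument of Schoen-Yau~\cite{SY76} and Cao-Shen-Zhu~\cite{CSZ}. It involves no area bound, and we use it twice. First, it shows that a stable hypersurface has no thin necks (Theorem~\ref{thm:sep}): a function which is almost $\{0,1\}$-valued and has small energy must be close to the indicator of a union of components. Second, it shows that a flat disk in a one-sided stable hypersurface extends to a much larger flat disk (Proposition~\ref{prop:extend}). For this we replace balls, whose area is unknown, by the mean value sets of an obstacle problem (see \cite{Caf,BH}), whose area is prescribed. A Pohozaev identity forces these sets to grow as they do in $\R^n$, and hence to be single-sheeted.

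Given these tools, the proof of Theorem~\ref{thm:main} runs as follows. A barrier argument shows that at large scales $M$ comes close to a regular point of the tangent cone $\bC$ of $\Sigma$. By Theorem~\ref{thm:curv}, $M$ then contains a graph over almost all of $\bC$. This graph can be attached to the rest of $M$ only near $\sing\bC$, which has zero capacity, so by Theorem~\ref{thm:sep} it accounts for an entire component.

\section{Preliminaries}\label{sec:prelim}

We write $X$ for the position vector and $h=x_{n+1}$ for the height, and identify $\R^n$ with $\{h=0\}$. Balls centered at $0$ in $\R^{n+1}$ and $\R^n$ are denoted by $B_r$ and $B^n_r$, and $\omega_n=|B_1^n|$. For an immersed $M$, functions, areas and components refer to the abstract manifold, and $M\cap B_r$ means the preimage of $B_r$. We say $M$ \emph{contains} a graph if an open subset of $M$ is mapped diffeomorphically onto it. Constants $c$ depend only on $n$ unless we say otherwise, and $2^*=2n/(n-2)$.

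\subsection{Minimizing boundaries}
We refer to \cite{SimonGMT} for sets of finite perimeter and varifolds. A minimizing boundary in $U$ is a non-empty set $\Sigma=\del E\cap U$, where $E$ is open, minimizes perimeter among its compact perturbations in $U$, and is normalized so that $\Sigma$ is the support of the perimeter measure. The density ratios $\theta_\Sigma(0,r)=|\Sigma\cap B_r|/(\omega_nr^n)$ are monotone, and bounded by a constant $\Theta_n$, as long as $B_r\subset U$. Minimizing boundaries are compact, the convergence being smooth and with multiplicity one near regular points of the limit. We have $\haus^{n-2}(\sing\Sigma)=0$, so $\sing\Sigma$ has zero capacity in $\Sigma$. If $\bC$ is a minimizing cone, then $\reg\bC\cap B_r$ is connected for every $r$ by \cite{BG72}.

\begin{lemma}\label{lem:max}
Let $\bC=\del E$ be a minimizing cone, and $V$ a stationary integral $n$-varifold in $B_1$ with $0\in\spt V$ and $E\cap\spt V=\emptyset$. Then $\bC\cap B_1\subset\spt V$.
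\end{lemma}

\begin{proof}
By Ilmanen~\cite{Ilm}, if the supports of two stationary integral $n$-varifolds meet in a set of zero $\haus^{n-2}$-measure, then they are disjoint. So $\spt V$ meets $\reg\bC$. By the maximum principle of Solomon-White~\cite{SW} it contains the connected set $\reg\bC\cap B_1$, and hence its closure in $B_1$.
\end{proof}

\subsection{Stable hypersurfaces}
Let $M$ be minimal with unit normal $\nu$ and metric $g$. Put $A=\nabla\nu$, $\phi=X\cdot\nu$ and $X^T=X-\phi\nu$. Then $\Delta h=0$, and
\begin{equation}\label{eqn:basic}
\nabla X^T=g-\phi A,\quad \mdiv X^T=n,\quad |\nabla\phi|\leq|X||A|,\quad |\phi|\leq|X||\nabla h|+|h|.
\end{equation}
For compactly supported $\zeta\in W^{1,2}(M)$ we have the Michael-Simon inequality~\cite{MS} and, if $\spt\zeta\subset B_r$, the Poincar\'e inequality which follows from $\mdiv X^T=n$:
\begin{equation}\label{eqn:sob}
\|\zeta\|_{2^*}\leq c\|\nabla\zeta\|_2,\qquad \|\zeta\|_2\leq cr\|\nabla\zeta\|_2 .
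\end{equation}
Stability means that $\int|A|^2\zeta^2\leq\int|\nabla\zeta|^2$ for all such $\zeta$.

\begin{lemma}\label{lem:hessian}
Let $M$ be stable.
\begin{enumerate}
\item If $\psi\in W^{2,2}(M)$ has compact support, then
\[
\big\||A||\nabla\psi|\big\|_2+\|\nabla\psi\|_{2^*}\leq c\|\Delta\psi\|_2 .
\]
\item If $\psi$ is harmonic and $\zeta$ is Lipschitz with compact support, then
\[
\|\zeta\nabla\psi\|_{2^*}\leq c\big\||\nabla\psi||\nabla\zeta|\big\|_2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $w=|\nabla\psi|$. Since $A$ is trace-free, the Gauss equation gives
\[
\mathrm{Ric}(\nabla\psi,\nabla\psi)=-|A\nabla\psi|^2\geq-\tfrac{n-1}{n}|A|^2w^2 .
\]
In case (1), stability gives $\int|A|^2w^2\leq\int|\nabla w|^2\leq\int|\nabla^2\psi|^2$. The integrated Bochner formula then shows $\int(\Delta\psi)^2\geq\frac1n\int|\nabla^2\psi|^2$, and we conclude by \eqref{eqn:sob}. In case (2) we have $w\Delta w\geq-\frac{n-1}{n}|A|^2w^2$ weakly, so
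\[
\int|\nabla(\zeta w)|^2\leq\int w^2|\nabla\zeta|^2+\frac{n-1}{n}\int|A|^2\zeta^2w^2
\leq\int w^2|\nabla\zeta|^2+\frac{n-1}{n}\int|\nabla(\zeta w)|^2 .
\]
We absorb the last term and apply \eqref{eqn:sob}.
\end{proof}

\section{Barriers}\label{sec:barriers}

Theorems~\ref{thm:main} and \ref{thm:area} will both be reduced to the following situation.
\begin{enumerate}
\item[($*$)] We have radii $L_j\to\infty$, and minimizing boundaries $\Sigma_j=\del E_j$ in $B_{L_j}$ converging to a cone $\bC=\del E$, with $E_j\to E$. The hypersurface $M_j$ is stable in $B_{L_j}$ and disjoint from $\overline{E_j}$, and $N_j$ is a component of $M_j\cap B_3$ with $\dist(0,N_j)\to0$.
\end{enumerate}
In this section we show that $N_j$ cannot approach $\bC$ only at singular points. The $N_j$ need not converge as varifolds, so we insert a barrier of bounded area between $\Sigma_j$ and $N_j$, in the spirit of \cite{HM,Ilm}. Stability is not used here.

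\begin{lemma}\label{lem:barrier}
Assume $(*)$. Then $\dist(p,N_j)\to0$ for every $p\in\bC\cap\del B_1$.
\end{lemma}

\begin{proof}
Otherwise there is $\eps\in(0,1/10)$ so that $N_j\cap B_{3\eps}(p)=\emptyset$ along a subsequence. Fix $j$ large, let $d$ be the distance to the compact set $\overline{N_j}$, and put $G=(E_j\cup B_{2\eps}(p))\cap B_2$. Choose $t\in(0,\eps/2)$, depending on $j$, so that $d\geq2t$ on $G$. Let $F_j$ minimize the perimeter $P(\,\cdot\,;B_2)$ among subsets of $\{d\geq t\}$ which agree with $G$ in $B_2\setminus B_1$. Then $P(F_j;B_2)\leq P(G;B_2)\leq c$.

The constraint is not felt. Indeed, at points of $B_2\cap\{0<d<1/2\}$ the nearest points of $\overline{N_j}$ are interior points. Since $N_j$ is minimal, $\Delta d\leq0$ on this set in the barrier sense, and hence as a distribution. Let $F\subset\{d\geq t/2\}$ agree with $G$ in $B_2\setminus B_1$. The divergence theorem, applied to $\nabla d$ on $F\cap\{d<s\}$ for almost every $s\in(t,2t)$, gives
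\[
P(F\cap\{d>s\};B_2)\leq P(F;B_2).
\]
Therefore $P(F_j;B_2)\leq P(F;B_2)$. In particular $F_j$ minimizes perimeter in all sufficiently small balls in $B_1$, and its boundary defines a stationary integral varifold $V_j$ in $B_1$.

Consider the cap $S=B_1\cap\{X\cdot p>1-\eps^2\}$, which is compactly contained in $B_{2\eps}(p)$. Both $E_j$ and half-spaces minimize perimeter. By submodularity of the perimeter, taking the union of $F_j$ with $E_j\cap B_2$, and then with $S$, does not increase its perimeter. So we may assume that $F_j$ contains both of these sets.

Along a subsequence $V_j\to V$, and by monotonicity the supports converge locally in Hausdorff distance. Thus $\spt V$ misses $E$ and $S$. Both $E_j$ and $N_j$ contain points tending to $0$, and the segment joining them must cross $\spt V_j$. Hence $0\in\spt V$. Since $\bC$ meets $S$, this contradicts Lemma~\ref{lem:max}.
\end{proof}

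\section{Separation of sheets}

For $\chi\in W^{1,2}(M\cap B_r)$ with values in $[0,1]$, put $m(\chi)=\min\{\chi,1-\chi\}$ and
\[
Y(\chi,r)=\int_{M\cap B_r}|\nabla\chi|^2+m(\chi)^2 .
\]
The next result says that any transition between the values $0$ and $1$ costs a definite amount of energy. It is important that the constants do not depend on the area of $M$.

\begin{theorem}[Separation]\label{thm:sep}
There is $\eps_0(n)>0$ so that the following holds. Let $M$ be stable in a neighborhood of $\overline{B_2}$, and suppose $Y(\chi,2)\leq\eps_0$. Then there is a union $M'$ of components of $M\cap B_1$ such that
\[
\int_{M\cap B_1}(\chi-1_{M'})^2\leq c\,Y(\chi,2).
\]
\end{theorem}

\begin{proof}
Let $1\leq r-\sigma<r\leq2$, let $\chi$ be defined on $M\cap B_r$, and write $Y=Y(\chi,r)$. We first construct $\chi'$ with values in $[0,1]$ such that
\begin{equation}\label{eqn:step}
Y(\chi',r-\sigma)\leq c(\sigma^{-2}Y)^{n/(n-2)},\qquad \int_{M\cap B_r}(\chi'-\chi)^2\leq cY .
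\end{equation}

Let $\psi$ be the harmonic function on $M\cap B_r$ with $\psi-\chi\in W_0^{1,2}$. Then $0\leq\psi\leq1$ and $\int|\nabla\psi|^2\leq Y$. By \eqref{eqn:sob} we have $\int(\psi-\chi)^2\leq cY$, and so $\int m(\psi)^2\leq cY$. Take a cutoff $\zeta$ supported in $B_r$, equal to $1$ on $B_{r-\sigma}$, with $|\nabla\zeta|\leq2/\sigma$. By \eqref{eqn:sob} and Lemma~\ref{lem:hessian}(2),
\[
\|\zeta m(\psi)\|_{2^*}^2+\|\zeta\nabla\psi\|_{2^*}^2\leq c\sigma^{-2}Y .
\]
In particular the set $S=\{1/3\leq\psi\leq2/3\}\cap B_{r-\sigma}$ has area $|S|\leq c(\sigma^{-2}Y)^{n/(n-2)}$.

Define $\chi'=\min\{(3\psi-1)_+,1\}$. In $B_{r-\sigma}$ both $\nabla\chi'$ and $m(\chi')$ vanish outside $S$. So by H\"older's inequality
\[
Y(\chi',r-\sigma)\leq9|S|^{2/n}\|\zeta\nabla\psi\|_{2^*}^2+|S|\leq c(\sigma^{-2}Y)^{n/(n-2)}.
\]
Since $|\chi'-\psi|\leq m(\psi)$, the second bound in \eqref{eqn:step} holds as well.

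We now iterate \eqref{eqn:step} along the radii $r_k=1+2^{-k}$, starting from $\chi_0=\chi$. We obtain functions $\chi_k$ for which $Y_k=Y(\chi_k,r_k)$ satisfies $Y_{k+1}\leq c(4^{k+1}Y_k)^{n/(n-2)}$. If $\eps_0$ is small, it follows by induction that $Y_k\leq2^{-nk}Y_0$. Hence $\chi_k$ converges in $L^2(M\cap B_1)$ to a function $\chi_\infty$ with $\|\chi_\infty-\chi\|_2^2\leq cY_0$. Since $\nabla\chi_\infty=0$ and $m(\chi_\infty)=0$, it is the indicator of a union of components.
\end{proof}

\section{Growth of flat disks}

\begin{prop}\label{prop:extend}
Given $K\geq2$, there is $\delta_0(n,K)>0$ so that the following holds. Let $M$ be stable in $B_{6K}$, with $h>0$ on $M$. Suppose $M$ contains the graph $D$ of a function $u:B_1^n\to(0,\delta_0)$. Then $u$ extends to a function on $B_K^n$, with $|Du|\leq1/2$, whose graph is contained in $M$.
\end{prop}

\begin{proof}
Suppose not, and take a sequence of counterexamples with $\sup u\to0$. We omit the index. By interior estimates for the minimal surface equation, $D$ converges smoothly to $B_1^n$ on compact subsets. In this proof constants $c$ may depend on $K$, and $o(1)$ denotes a quantity tending to $0$ along the sequence, uniformly in the parameter $\rho\in[1/2,R]$, where $R=5K$.

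\medskip
\textbf{Step 1: The Euclidean model.} Let $f(r)=a(1-4R^2r^2)_+^3$, where $a$ is chosen so that $\int_{\R^n}f(|x|)\,dx=\omega_n$, and put $f_\rho(r)=f(r/\rho)$. This function vanishes for $r\geq1/2$. Let $v_\rho$ be the radial $C^{1,1}$ function on $\R^n$ with
\[
\Delta v_\rho=1_{B^n_\rho}-f_\rho,\qquad v_\rho=0\ \text{ for }r\geq\rho .
\]
For $r\leq\rho$, the quantity $1-nv_\rho'(r)/r$ is the average of $f_\rho$ over $B_r^n$. This average is non-increasing in $r$, exceeds $1$ for $r<\rho$, and equals $1$ at $r=\rho$. Therefore $v_\rho$ is positive and decreasing on $[0,\rho)$, and $v_\rho'/r$ is non-decreasing on $(0,\infty)$. By scaling, the energy $I_0(\rho)=\frac12\int_{\R^n}|Dv_\rho|^2$ equals $\rho^{n+2}I_0(1)$.

We regard $v_\rho$ and $f_\rho$ as functions on $M$ by setting $r=|X|$. Then
\begin{equation}\label{eqn:super}
\Delta_Mv_\rho=n\frac{v_\rho'}{r}+\frac{|X^T|^2}{r}\Big(\frac{v_\rho'}{r}\Big)'
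\leq n\frac{v_\rho'}{r}+r\Big(\frac{v_\rho'}{r}\Big)'\leq1-f_\rho .
\end{equation}

\medskip
\textbf{Step 2: The obstacle problem.} We place the source on the disk $D$ only. Define
\[
F_\rho=f_\rho1_D,\qquad G_\rho=\rho\,\del_\rho F_\rho=-rf_\rho'1_D\geq0 .
\]
These are compactly supported $C^1$ functions on $M$. Let $\psi=\psi_\rho$ be the unique minimizer of
\[
J_\rho(\psi)=\int_M\tfrac12|\nabla\psi|^2+(1-F_\rho)\psi
\]
among non-negative functions in $W_0^{1,2}(M\cap B_{R+1})$, and put $\Omega=\{\psi>0\}$. By the standard theory of the obstacle problem \cite[Chapter IV]{KS}, $\psi\in W^{2,p}_{loc}$ for every $p<\infty$, and $\Delta\psi\leq1-F_\rho$ with equality in $\Omega$. As $\Delta\psi=0$ almost everywhere outside $\Omega$, we can write
\[
\Delta\psi=\Theta-F_\rho,\qquad 1_\Omega\leq\Theta\leq1 .
\]
By \eqref{eqn:super} the function $v_\rho$ is a non-negative supersolution, so
\begin{equation}\label{eqn:comp}
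0\leq\psi\leq v_\rho\leq c .
\end{equation}
In particular $\psi$ has compact support in $\overline{B_\rho}$. Integrating $\Delta\psi$ against the harmonic functions $1$ and $h$ gives
\begin{equation}\label{eqn:mean}
|\Omega|\leq\int\Theta=\int F_\rho\leq c,\qquad \int\Theta h=\int F_\rho h=o(1).
\end{equation}
Thus $|\Delta\psi|\leq c$ and $\|\Delta\psi\|_2\leq c$, and Lemma~\ref{lem:hessian}(1) gives
\begin{equation}\label{eqn:cz}
\big\||A||\nabla\psi|\big\|_2+\|\nabla\psi\|_{2^*}\leq c .
\end{equation}

We now use the hypothesis $h>0$. Since $\Delta h^2=2|\nabla h|^2$, by \eqref{eqn:mean} we have
\[
2\int\psi|\nabla h|^2=\int h^2\Delta\psi\leq\int\Theta h^2\leq c\int\Theta h=o(1),
\]
and likewise $\int\psi h^2\leq c\int\Theta h=o(1)$. So $\int\psi\phi^2=o(1)$ by \eqref{eqn:basic}. An integration by parts, together with $|\nabla\phi|\leq c|A|$ and \eqref{eqn:cz}, yields
\begin{align*}
\int\phi^2|\nabla\psi|^2&=-\int\psi\phi^2\Delta\psi-2\int\psi\phi\,\nabla\phi\cdot\nabla\psi\\
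&\leq c\int\psi\phi^2+c\Big(\int\psi\phi^2\Big)^{1/2}=o(1).
\end{align*}
Using \eqref{eqn:cz} once more, we arrive at
\begin{equation}\label{eqn:err}
\int\phi\,A(\nabla\psi,\nabla\psi)=o(1).
\end{equation}

\medskip
\textbf{Step 3: The energy grows as in $\R^n$.} Let $I(\rho)=-J_\rho(\psi_\rho)$. Testing the equation with $\psi$ gives
\[
2I(\rho)=\int|\nabla\psi|^2=\int(F_\rho-1)\psi .
\]
By \eqref{eqn:basic} we have the Pohozaev identity
\[
\int\Delta\psi\,(X^T\cdot\nabla\psi)=\frac{n-2}{2}\int|\nabla\psi|^2+\int\phi\,A(\nabla\psi,\nabla\psi).
\]
Since $\nabla\psi=0$ outside $\Omega$, its left hand side equals
\[
\int(1-F_\rho)X^T\cdot\nabla\psi=2nI(\rho)+\int\psi\,X^T\cdot\nabla F_\rho .
\]
Here $X^T\cdot\nabla F_\rho=-(1-\phi^2/r^2)G_\rho$, and $G_\rho\leq cr^2$. So by \eqref{eqn:err} and $\int\psi\phi^2=o(1)$,
\begin{equation}\label{eqn:poh}
(n+2)I(\rho)=\int\psi_\rho G_\rho+o(1).
\end{equation}
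The same computation on $\R^n$ gives $(n+2)I_0(\rho)=-\int_{\R^n}v_\rho\,rf_\rho'$, and therefore
\begin{equation}\label{eqn:poh0}
(n+2)I_0(\rho)=\int v_\rho G_\rho+o(1).
\end{equation}

We have $I(\rho')\geq-J_{\rho'}(\psi_\rho)$, with equality when $\rho'=\rho$. Hence $I$ is Lipschitz, and $\rho I'(\rho)=\int\psi_\rho G_\rho$ almost everywhere. Thus \eqref{eqn:poh} says that $(\rho^{-n-2}I)'=o(1)$. At $\rho=1/2$ we can use $v_{1/2}1_D$ as a competitor, which gives $I(1/2)\geq I_0(1/2)-o(1)$. It follows that
\[
I(R)\geq I_0(R)-o(1).
\]

From now on $\rho=R$, and we drop the subscript from $v,F,G$. By \eqref{eqn:comp}, \eqref{eqn:poh} and \eqref{eqn:poh0} we get $0\leq\int G(v-\psi)\leq o(1)$. The formula for $f$ shows $F\leq cr^{-2}G$. So for every $\eta>0$ we have $\int F(v-\psi)\leq c\eta^{-2}\int G(v-\psi)+c\eta^n$, and hence
\begin{equation}\label{eqn:source}
\int F(v-\psi)=o(1).
\end{equation}

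\medskip
\textbf{Step 4: The set $\Omega$ has one sheet.} Green's identity and \eqref{eqn:super} give
\[
\int_\Omega v-\int Fv\leq\int v\Delta\psi=\int\psi\Delta v\leq\int\psi(1-f_R).
\]
Rearranging, and using \eqref{eqn:source},
\begin{equation}\label{eqn:single}
\int_\Omega(v-\psi)+\int_{M\setminus D}f_R\psi\leq\int F(v-\psi)=o(1).
\end{equation}

Let $t=v(4K)/3$, a fixed positive number, and define $\chi=\min\{(\psi/t-1)_+,1\}$. On the set $S=\{t\leq\psi\leq2t\}\cap B_{4K}$ we have $v-\psi\geq t$, so $|S|=o(1)$ by \eqref{eqn:single}. By \eqref{eqn:cz},
\[
\int_{M\cap B_{4K}}|\nabla\chi|^2+m(\chi)^2\leq t^{-2}|S|^{2/n}\|\nabla\psi\|_{2^*}^2+|S|=o(1).
\]
After rescaling, Theorem~\ref{thm:sep} provides a union $M'$ of components of $M\cap B_{2K}$ with $\int_{M\cap B_{2K}}(\chi-1_{M'})^2=o(1)$.

Since $\chi\leq1_\Omega$, it follows from \eqref{eqn:mean} that $|M'|\leq c$ and $\int_{M'}h=o(1)$. By the compactness and constancy theorems, a subsequence of the $M'$ converges as varifolds in $B_{2K}$ to $\R^n$ with some constant multiplicity. Now \eqref{eqn:source} gives $\int_Df_R(1-\chi)=o(1)$, and \eqref{eqn:single} gives $\int_{M\setminus D}f_R\chi=o(1)$. Hence $M'$ contains $D$, and
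\[
\int_{M'}f_R=\int_{\R^n}f_R+o(1).
\]
So the multiplicity is one. By Allard's theorem $M'\cap B_{3K/2}$ is a single graph converging smoothly to $\R^n$. It extends $D$, which is a contradiction.
\end{proof}

\section{One-sided estimates and proof of main theorem}

To use Proposition~\ref{prop:extend} we need a flat disk to start from. We find one where $M$ is touched by a ball.

\begin{proof}[Proof of Theorem~\ref{thm:curv}]
Let $x\in M\cap B_\eps$, and let $N$ be the component of $M\cap B_{1/40}$ containing $x$. Let $q\in\overline N$ be a closest point to $-e_{n+1}$. Then $|q|^2+2h(q)\leq3\eps$, so for small $\eps$ the point $q$ lies in $N$. The unit vector $e$ in the direction of $q+e_{n+1}$ is normal to $N$ at $q$, and $|e-e_{n+1}|\leq c\sqrt\eps$. The choice of $q$ implies
\begin{equation}\label{eqn:floor}
(X-q)\cdot e\geq-\tfrac12|X-q|^2\qquad\text{on }N .
\end{equation}

We claim that for some small $r_0(n)$, a neighborhood of $q$ in $N$ is a graph of slope at most $1$ over the ball of radius $r_0$ in $T_qN$. Otherwise let $r<r_0$ be the largest radius for which this holds. By \eqref{eqn:floor}, the function $\tilde h=(X-q)\cdot e+100r^2$ is positive on $N\cap B_{13r}(q)$, and $\tilde h(q)=100r^2$. By the Harnack inequality, $\tilde h\leq cr^2$ on the part of the graph over the ball of radius $r/2$. If $r_0$ is small, we can apply Proposition~\ref{prop:extend} to $N$ at scale $r/2$, with $K=4$ and height function $\tilde h$. The graph then extends to radius $2r$ with slope at most $1/2$. This contradiction proves the claim.

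Now take $\eps$ small compared with $r_0$. Then $N$ contains a graph through $q$, of slope at most $2$, over $B^n_{r_0/2}$. Since $h>0$ and $h(q)\leq2\eps$, the Harnack inequality shows that its height is at most $c\eps$ over $B^n_{r_0/4}$. Apply Proposition~\ref{prop:extend} to $M$ at scale $r_0/4$, with $K=1/(5r_0)$. If $\eps(n)$ is small enough, the graph extends over $B^n_{1/20}$ with slope at most $1/2$. Its intersection with $B_{1/40}$ is open and closed in $M\cap B_{1/40}$, and contains $q$. Therefore it contains $N$, and in particular $x$.
\end{proof}

We return to the situation $(*)$ of Section~\ref{sec:barriers}.

\begin{lemma}\label{lem:sheets}
Assume $(*)$, and that either every $M_j$ is embedded or $\reg\bC$ is simply connected. Let $x_j\in M_j$ converge to $p\in\reg\bC$, and let $U\ni p$ be a connected open set with compact closure in $\reg\bC$. Then for large $j$ the hypersurface $M_j$ contains a normal graph over $U$ through $x_j$, and these graphs converge smoothly to $U$.
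\end{lemma}

\begin{proof}
We begin with the local statement. Suppose $y_j\in M_j$ converge to $q\in\reg\bC$. Near $q$ the $\Sigma_j$ converge smoothly to $\bC$, and $M_j$ lies on one side of $\Sigma_j$. So for small $r$ and large $j$, the set $M_j\cap B_r(q)$ lies on one side of a translate of $T_q\bC$ by a distance $O(r^2)$. By Theorem~\ref{thm:curv} at scale $r$, the point $y_j$ lies on a graph of slope at most $1/2$ over a disk of radius comparable to $r$. Any limit of these graphs is minimal, lies on one side of $\bC$, and touches $\bC$ at $q$. By the strong maximum principle it is contained in $\bC$. Thus $y_j$ lies on a normal graph over a fixed ball around $q$ in $\bC$, and these graphs converge smoothly to that ball. The radius can be chosen locally uniformly in $q$.

Consequently, for large $j$, the sheet through $x_j$ can be continued along any fixed path in $\reg\bC$, and the continuations converge to $\bC$. The result is unchanged by any fixed homotopy of the path, again for large $j$. Now $U$ lies in a compact connected submanifold with boundary of $\reg\bC$, whose fundamental group is finitely generated. So it suffices to show that, for large $j$, continuation around a fixed loop $\gamma$ returns to the original sheet. This is immediate if $\reg\bC$ is simply connected.

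Suppose instead that $M_j$ is embedded. On the line normal to $\bC$ at $\gamma(s)$, consider the segment from $\Sigma_j$ to the continued sheet. Its length tends to $0$, uniformly in $s$. By the local statement, for large $j$ each point of $M_j$ on this segment lies on a graph over a ball of fixed radius. These graphs are disjoint from each other and from $\Sigma_j$, and there are finitely many of them because $M_j$ is proper. Their number is therefore independent of $s$. At the two ends of the loop the segments lie on the same line, start at the same point, and both point away from $E_j$. As they meet $M_j$ equally often, they coincide.
\end{proof}

\begin{prop}\label{prop:mult}
Assume $(*)$, and that either every $M_j$ is embedded or $\reg\bC$ is simply connected. Then $N_j\to\bC$ as varifolds in $B_3$, with multiplicity one, and $|N_j|\to|\bC\cap B_3|$.
\end{prop}

\begin{proof}
Fix $p\in\reg\bC\cap\del B_1$. By Lemma~\ref{lem:barrier} there are $x_j\in N_j$ with $x_j\to p$, and Lemma~\ref{lem:sheets} gives graphs through $x_j$ over arbitrarily large compact subsets of $\reg\bC$. Since $\reg\bC\cap B_3$ is connected, $N_j$ contains the graph over any given compact subset of $\reg\bC\cap B_3$ once $j$ is large. It therefore suffices to show that $\limsup|N_j|\leq|\bC\cap B_3|$.

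Fix a small ball $U_0$ around $p$ in $\reg\bC$, and let $\eta>0$. Since $\sing\bC$ has zero capacity, there is $\chi\in C_c^\infty(\reg\bC)$ with $0\leq\chi\leq1$, equal to $1$ on $U_0$, such that
\[
\int_{\bC\cap B_7}|\nabla\chi|^2+(1-\chi)^2\leq\eta .
\]
Transplant $\chi$ to the graph through $x_j$, and extend it by zero to a smooth function $\chi_j$ on $M_j$. For large $j$ we have $\int_{M_j\cap B_6}|\nabla\chi_j|^2+m(\chi_j)^2\leq2\eta$. If $\eta$ is small, Theorem~\ref{thm:sep} at scale $3$ gives a union $M_j'$ of components of $M_j\cap B_3$ with
\[
\int_{M_j\cap B_3}(\chi_j-1_{M_j'})^2\leq c\eta .
\]
If also $c\eta<|U_0|/2$, then $M_j'$ meets the graph over $U_0$, and so contains $N_j$. Therefore
\[
\limsup_j|N_j|^{1/2}\leq|\bC\cap B_3|^{1/2}+(c\eta)^{1/2}.
\]
We let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:area}]
Take $\Lambda=2\Theta_n\omega_n$. Suppose there are counterexamples $\Sigma_j$, $M_j$ with $\delta_j\to0$, and let $N_j'$ be a component of $M_j\cap B_{\delta_j}$ of area greater than $\Lambda\delta_j^n$. We may replace $M_j$ by its component containing $N_j'$, which lies on one side of $\Sigma_j$.

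The density ratios $\theta_{\Sigma_j}(0,r)$ are monotone and bounded. By the pigeonhole principle there are $L_j\to\infty$ and $R_j\in[L_j\delta_j,1/L_j]$ such that
\[
\theta_{\Sigma_j}(0,L_jR_j)-\theta_{\Sigma_j}(0,R_j/L_j)\to0 .
\]
Along a subsequence $R_j^{-1}\Sigma_j$ then converges to a cone $\bC$. After rescaling by $R_j^{-1}$ we are in the situation $(*)$, with $N_j$ the component containing $R_j^{-1}N_j'$. Proposition~\ref{prop:mult} and the monotonicity formula for $N_j$ give $|N_j'|\leq(\Theta_n+o(1))\omega_n\delta_j^n$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $M$ is connected, we can write $\Sigma=\del E'$ with $M\cap\overline{E'}=\emptyset$. Choose $R_j\to\infty$ so that $R_j^{-1}\Sigma$ converges to a cone $\bC$. If $M$ is not embedded, choose them so that $\reg\bC$ is simply connected. Fix $x_0\in M$, and let $M(R)$ be the component of $M\cap B_R$ containing $x_0$. Then $(*)$ holds with $\Sigma_j=R_j^{-1}\Sigma$, $M_j=R_j^{-1}M$ and $N_j=R_j^{-1}M(3R_j)$. By Proposition~\ref{prop:mult},
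\begin{equation}\label{eqn:final}
\frac{|M(3R_j)|}{\omega_n(3R_j)^n}\to\theta_\bC(0)=\theta_\Sigma(\infty).
\end{equation}
In particular $\theta_M(\infty)\geq\theta_\Sigma(\infty)$.

For any fixed $r$, the compact set $M\cap\overline{B_r}$ is contained in $M(3R_j)$ for large $j$, because $M$ is connected. The monotonicity formula for $M(3R_j)$ and \eqref{eqn:final} give $|M\cap B_r|\leq\theta_\Sigma(\infty)\,\omega_nr^n$. Hence $\theta_M(\infty)=\theta_\Sigma(\infty)$.

Finally, let $R_j\to\infty$ be any sequence along which $R_j^{-1}\Sigma\to\bC$ and $R_j^{-1}M\to V$. By Lemma~\ref{lem:max}, the support of the integral varifold cone $V$ contains $\bC$. Since $V$ and $\bC$ have the same density, $V$ is $\bC$ with multiplicity one.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:liouville}]
If the link of $\bC_0$ is simply connected then so is $\reg\bC$. In either case Theorem~\ref{thm:main} gives $\theta_M(\infty)=\theta_\bC(0)$. By \cite[Theorem 1.1 and Remark 1.2]{ES}, a non-zero stationary integral varifold supported on one side of $\bC$, with density at infinity less than $2\theta_\bC(0)$, is $H(\lambda)\times\R^l$ with multiplicity one for some $\lambda$. We apply this to $M$, and note that $\lambda\neq0$ because $M$ misses $\bC$.
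\end{proof}

\end{document}
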